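# Hodge theory from the one-skeleton: nef combinatorial vector bundles, delta-matroids, and Coxeter matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove hard Lefschetz and the Hodge–Riemann relations for combinatorial fibrations over a projective toric or GKM variety. The fibration needs to exist, and the Lefschetz class needs to be ample, only over the torus-invariant curves. This gives the Kähler package for the projectivization of every nef combinatorial vector bundle. We deduce the Eur–Fink–Larson–Spink log-concavity conjecture for delta-matroids, log-concavity of the independent set numbers of all symplectic matroids, and Schubert positivity for Coxeter matroids of every Lie type. We also obtain the standard conjecture of Hodge type for projectivized toric vector bundles in every characteristic.

## 1. Introduction

### 1.1. Previous results

Crowley, Huh, Larson, Simpson and Wang [CHLSW] prove the Kähler package for a polymatroid by constructing a fan with the same support as the Bergman fan of a matroid, and then applying [AHK, ADH]. This method needs a matroid behind the object being studied. The strongest results in this direction are the following.

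- Larson and Partida [LP] prove the Kähler package for projective bundle rings built from matroids, using [AHK]. These rings model *globally generated* toric vector bundles. They note that the standard conjecture of Hodge type is open for projectivizations of general toric vector bundles.
- Larson and Stapledon [LS] deduce that the Schubert coefficients of matroids are nonnegative. Li [Li] extends this to flag matroids. Both results concern type A.
- Eur, Fink, Larson and Spink [EFLS] prove log-concavity theorems for delta-matroids that have an *enveloping matroid*, and conjecture them for all delta-matroids.
- Spink [Sp] proves Bloch–Gieseker inequalities for combinatorial ample bundle data on toric *surfaces*. He remarks that existing combinatorial Hodge theory reaches only the analogues of globally generated bundles.

We show that positivity on invariant curves is enough. The proof of the main theorem uses neither Bergman fans nor [AHK].

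### 1.2. The main theorem

Cohomology has real coefficients and is graded by half the topological degree. Let $A=A^0\oplus\dots\oplus A^n$ be a graded algebra with a linear map $\deg\colon A^n\to\mathbb R$. A class $\ell\in A^1$ **has the Kähler package** if, for every $k\le n/2$:

- $\ell^{n-2k}\colon A^k\to A^{n-k}$ is bijective;
- $(-1)^k\deg(\ell^{n-2k}x^2)>0$ for every nonzero $x\in A^k$ with $\ell^{n-2k+1}x=0$.

These conditions imply Poincaré duality.

Let $T$ be a complex torus and $S=H_T(\mathrm{pt})$. A **base** is a connected projective $T$-variety $X$ of dimension $d\geq1$ that is either a simplicial toric variety, or smooth with finitely many orbits of dimension at most one. Its **vertices** are the fixed points. Its **edges** are the invariant curves $C\cong\mathbb P^1$. For a vertex $v\in C$, let $\alpha_{v,C}$ be the weight of $T$ on the tangent line of $C$ at $v$.

**Definition.** A **skeletal fibration** over $X$ of relative dimension $m$ consists of the following data.

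1. For each vertex $v$, a smooth connected projective $T$-variety $Y_v$ of dimension $m$, all of whose cohomology has type $(p,p)$.
2. For each edge $C$ with vertices $v,w$, a smooth projective equivariant morphism $Y_C\to C$ with fibers $Y_v$ and $Y_w$ over $v$ and $w$.
3. A commutative graded $H_T(X)$-algebra $\mathcal R$, free of finite rank, with an $H_T(X)$-linear map $\pi_*\colon\mathcal R\to H_T(X)$ of degree $-m$.
4. Graded $H_T(X)$-algebra maps $\mathcal R\to H_T(Y_C)$ and $\mathcal R\to H_T(Y_v)$, compatible with restriction. They must induce isomorphisms $\mathcal R\otimes_{H_T(X)}H_T(v)\cong H_T(Y_v)$ that carry $\pi_*$ to $\int_{Y_v}$.

Put $R=\mathcal R/S^{>0}\mathcal R$ and $\deg=\int_X\pi_*\colon R^{d+m}\to\mathbb R$. A class in $R^1$ is **ample** if its image on every $Y_C$ is ample.

No variety over $X$ with cohomology ring $R$ is assumed to exist.

**Theorem A.** *For every skeletal fibration, every ample class has the Kähler package on $R$.*

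### 1.3. Consequences

A **combinatorial vector bundle** $E$ of rank $r\ge1$ on $X$ assigns a multiset $E_v$ of $r$ characters to each vertex. To each edge $C$ with vertices $v,w$ it assigns a bijection $E_v\to E_w$, $u\mapsto u'$, with $u-u'\in\mathbb Z\alpha_{v,C}$. Let $d(E,C)$ be the least of the integers $(u-u')/\alpha_{v,C}$. Call $E$ **nef** if every $d(E,C)\ge0$, and **ample** if every $d(E,C)>0$. For actual toric vector bundles these are the usual notions [HMP].

The Chern and Segre classes of $E$ in $H_T(X)$ are defined by their restrictions to the vertices:
$$c(E,y)_v=\prod_{u\in E_v}(1+yu),\qquad s(E,x)_v=\prod_{u\in E_v}(1-xu)^{-1}.$$

**Theorem B.** *Let $E_1,\dots,E_p$ be combinatorial vector bundles on a base $X$, of ranks $r_1,\dots,r_p$. Put*
$$R=H(X)[\zeta_1,\dots,\zeta_p]\Big/\Big(\sum_k(-1)^kc_k(E_i)\,\zeta_i^{r_i-k}:1\le i\le p\Big),$$
*with $\deg\big([\mathrm{pt}]\prod_i\zeta_i^{r_i-1}\big)=1$. Suppose that $\eta\in H^1(X)$ and $a_1,\dots,a_p>0$ satisfy*
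$$\deg_C\eta+\sum_i a_i\,d(E_i,C)>0\quad\text{for every edge }C.$$
*Then $\eta+\sum_i a_i\zeta_i$ has the Kähler package on $R$. In particular, this holds if $\eta$ is ample and every $E_i$ is nef.*

A homogeneous polynomial $\sum c_\beta x^\beta$ is **denormalized Lorentzian** if $\sum c_\beta x^\beta/\beta!$ is Lorentzian [BH] or zero. Its coefficients are then nonnegative, and are log-concave without internal zeros in every direction $e_i-e_j$.

**Theorem C.**

1. *Let $\mathcal E$ be any toric vector bundle on a smooth projective toric variety over any algebraically closed field. The standard conjecture of Hodge type holds for every ample class on $\mathbb P(\mathcal E)$.*
2. *If $E_i$ and $F_j$ are nef combinatorial vector bundles on a base $X$, then $\int_X\prod_i s(E_i,x_i)\prod_j c(F_j,y_j)$ is denormalized Lorentzian.*
3. *If $E$ is nef and $\lambda$ is a partition of $\dim X$, then $\int_X s_\lambda(E)\ge0$. The inequality is strict if $E$ is ample and $\lambda$ has at most $\operatorname{rk}E$ parts.*

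Symplectic matroids and their $U$-polynomials are defined in Section 6. Delta-matroids are the symplectic matroids of maximal rank.

**Theorem D.** *Let $M$ be a symplectic matroid on $[n]\sqcup[\bar n]$, with $I_k$ independent sets of size $k$. Then*
$$I_k^2\ \ge\ \frac{n-k+1}{n-k}\,I_{k-1}I_{k+1}\qquad(0<k<n),$$
*and*
$$(y+w)^n\,U_M\Big(\frac{2z+x}{y+w},\frac{y-z}{y+w}\Big)$$
*is denormalized Lorentzian. If $M$ is a delta-matroid, then so is*
$$(y+q)^n\,U_M\Big(\frac{x}{y+q},\frac{y-q}{y+q}\Big).$$
*In particular, [EFLS, Conjecture 1.5] is true.*

Let $G$ be a complex adjoint semisimple group with Weyl group $W$, and let $X_W$ be the toric variety of the Weyl chambers. A Coxeter matroid $M$ for $G/P$ defines a ring map $f_M^*\colon H(G/P)\to H(X_W)$, recalled in Section 7. When $M$ is realized by a point of $G/P$, this is pullback along the map from $X_W$ onto the torus orbit closure of that point.

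**Theorem E.** *For every Coxeter matroid $M$ and every Schubert class $\sigma\in H^k(G/P)$, the class $f_M^*\sigma$ has nonnegative degree on every $k$-dimensional torus orbit closure in $X_W$.*

### 1.4. Method

We replace the Hodge–Riemann forms by the single equivariant form $\int xy\,e^{s\ell}$, evaluated at a generic cocharacter. For large $s$, localization determines its signatures, and this uses only the edges. The region where the signatures are correct has convex components. A path through the ample cone of the base shows that the relevant component reaches $s=0$. A Cauchy–Schwarz inequality then excludes degeneration at $s=0$.

The convexity is modeled on the convexity of polarizing cones due to Kashiwara and Kawai [KK]. Lemma 2.2 is an elementary form of Griffiths' curvature computation for Hodge bundles, and Lemma 2.3 is in the spirit of the Schwarz lemma for period maps. Lemma 4.1 adapts the Morse-theoretic bases of [Ki, GZ].

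## 2. Linear algebra

Let $V$ be a finite-dimensional real vector space with a basis whose elements are assigned degrees in $\mathbb Z_{\ge 0}$. Let $V_k$ be the span of the basis vectors of degree at most $k$. A symmetric form $Q$, or its Gram matrix, is **polarized** if it is nondegenerate on every $V_k$ and $(-1)^kQ$ is positive definite on
$$U_k=V_k\cap V_{k-1}^{\perp}.$$

This condition prescribes the signature on each $V_k$. So it is open, and it persists along any path on which the determinants on the $V_k$ do not vanish. It is preserved by orthogonal sums and tensor products. It is also preserved by raising all degrees by $\lambda$ while multiplying the form by a scalar of sign $(-1)^\lambda$.

A **filtered space of weight $n$** is such a $V$, with degrees in $\{0,\dots,n\}$, together with a symmetric form $Q$ and a finite-dimensional vector space $\mathfrak a$ acting by commuting self-adjoint operators. We require that:

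- the numbers $h_j=\dim V_j/V_{j-1}$ satisfy $h_j=h_{n-j}$;
- $Q(V_i,V_j)=0$ when $i+j<n$;
- $aV_k\subseteq V_{k+1}$ for all $a\in\mathfrak a$.

Define
$$Q_a(x,y)=Q(e^ax,y),\qquad \tau_k(a)=\big|\det Q_a|_{V_k}\big|,\qquad \tau=\prod_{k=0}^n\tau_k,$$
and let $\Omega\subseteq\mathfrak a$ be the open set where $Q_a$ is polarized.

The associated graded space $\operatorname{gr}V$ inherits a form pairing degree $j$ with degree $n-j$, and operators $\bar a$ of degree one. For basis vectors $x,y$ of degrees $i,j$, put
$$\Gamma(s)_{xy}=s^{i+j-n}\,Q_{sa}(x,y).\tag{1}$$
Since $Q(a^px,y)=0$ for $p+i+j<n$, the matrix $\Gamma(s)$ is entire in $s$. Its value $\Gamma(0)$ is the Gram matrix of $Q_{\bar a}$ on $\operatorname{gr}V$.

**Lemma 2.1.** *The operator $\bar a$ has the Kähler package on $\operatorname{gr}V$ if and only if $Q_{\bar a}$ is polarized. In that case, for $k\le n/2$,*
$$\tau_k(\bar a)=c_k\prod_{j\le k}\big|\det Q(\bar a^{\,n-2j}\,\cdot\,,\cdot)|_{\operatorname{gr}_jV}\big|,\tag{2}$$
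*where $c_k>0$ does not depend on $a$.*

*Proof.* Suppose $Q_{\bar a}$ is polarized. Let $x\neq0$ have degree $k\le n/2$ and satisfy $\bar a^{\,n-2k+1}x=0$. Then $x$ is $Q_{\bar a}$-orthogonal to all lower degrees, so $(-1)^kQ(\bar a^{\,n-2k}x,x)>0$. In particular $\bar a^{\,n-2k}$ is injective in degree $k$, and hence bijective.

Conversely, the Kähler package splits $\operatorname{gr}V$ orthogonally into strings $x,\bar ax,\dots,\bar a^{\,l}x$. Here $x$ has degree $k$, $l=n-2k$, and $Q(\bar a^{\,l}x,x)=(-1)^k$. On such a string the Gram matrix of $Q_{\bar a}$ is $(-1)^k$ times
$$\big(1/(l-i-j)!\big)_{0\le i,j\le l},$$
where reciprocals of negative factorials are zero. Multiplying row $i$ by $(l-i)!$ turns column $j$ into a monic polynomial of degree $j$ in $l-i$. By the Vandermonde formula, the leading minor of size $j+1$ has sign $(-1)^{j(j+1)/2}$. So each string is polarized.

In the basis of strings, $\tau_k$ depends only on the $h_j$, and each determinant on the right of (2) has absolute value $1$. A graded change of basis scales both sides of (2) equally. ∎

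**Lemma 2.2.** *Each $\log\tau_k$ is concave on every segment in $\Omega$. Every connected component of $\Omega$ is convex.*

*Proof.* Fix $a\in\Omega$ and $\mu\in\mathfrak a$. Give $V=\bigoplus U_k$ the Euclidean inner product $\bigoplus(-1)^kQ_a$. The operator $\mu$ is $Q_a$-self-adjoint and raises the filtration by at most one. Therefore
$$\mu=\theta+D-\theta^*,$$
where $\theta U_k\subseteq U_{k+1}$, the operator $D=D^*$ preserves each $U_k$, and adjoints are Euclidean. In Hilbert–Schmidt norms,
$$\operatorname{tr}\mu^2=\|D\|^2-2\|\theta\|^2.\tag{3}$$

Let $P$ be the orthogonal projection onto $V_k$. Let $G(s)$ be the Gram matrix of $Q_{a+s\mu}$ on $V_k$. At $s=0$, the matrices $G^{-1}G'$ and $G^{-1}G''$ represent $P\mu P$ and $P\mu^2P$. Hence
$$(\log\tau_k)'=\operatorname{tr}D|_{V_k},\qquad(\log\tau_k)''=\operatorname{tr}\big(P\mu(1-P)\mu P\big)=-\big\|\theta|_{U_k}\big\|^2.\tag{4}$$
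This proves concavity.

Let $\Omega_0$ be the component containing $a$. The set of $b\in\Omega_0$ with $[a,b]\subset\Omega$ is nonempty and open. On each such segment, $\tau\ge\min(\tau(a),\tau(b))$. This inequality passes to limits of $b$ within $\Omega_0$, so $\tau$ does not vanish on the limiting segment. The set is therefore also closed in $\Omega_0$, and equals $\Omega_0$. ∎

**Lemma 2.3.** *If $s\mu\in\Omega$ for all small $s>0$, then $\bar\mu$ has the Kähler package on $\operatorname{gr}V$.*

*Proof.* Let $\Gamma_k(s)$ be the submatrix of (1) for $V_k$, with $a=\mu$. Then
$$\tau(s\mu)=s^{\nu_0}\prod_k|\det\Gamma_k(s)|,$$
where, using $h_j=h_{n-j}$,
$$\nu_0=\sum_j(n+1-j)(n-2j)h_j=2\sum_j\Big(\frac n2-j\Big)^2h_j.$$
Let $\nu\ge\nu_0$ be the order of vanishing of $\tau(s\mu)$ at $s=0$. It suffices to prove $\nu\le\nu_0$. Indeed, every $\det\Gamma_k(0)$ is then nonzero, so $\Gamma(0)$ is polarized and Lemma 2.1 applies.

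Decompose $\mu=\theta+D-\theta^*$ at the point $s\mu$. Let $\Lambda$ act on $U_j$ by $n/2-j$, so that $\|\Lambda\|^2=\nu_0/2$. Summing (4) over $k$ gives
$$\operatorname{tr}(\Lambda D)+\Big(\frac n2+1\Big)\operatorname{tr}\mu=(\log\tau)'=\frac\nu s+O(1),$$
$$\|\theta\|^2=-(\log\tau)''=\frac{\nu}{s^2}+O(1).$$
The traces of $\mu$ and $\mu^2$ do not depend on $s$. So $\operatorname{tr}(\Lambda D)=\nu/s+O(1)$, and (3) gives $\|D\|^2=2\nu/s^2+O(1)$. Multiply the inequality $\operatorname{tr}(\Lambda D)^2\le\|\Lambda\|^2\|D\|^2$ by $s^2$ and let $s\to0$. The result is $\nu^2\le\nu_0\nu$. ∎

## 3. Input from geometry

We view $S$ as the ring of polynomial functions on cocharacters. We write $P_Z(q)$ for the Poincaré polynomial of $Z$. The following facts are standard [AB, Br, GKM, Ki].

**(G) Bases.** At each vertex $v$ of $X$ there are $d$ edges, and their weights are pairwise linearly independent. The ring $H_T(X)$ is free over $S$. It consists of the tuples $(f_v)\in\bigoplus_vS$ with $f_v\equiv f_w$ modulo $\alpha_{v,C}$ along every edge. For $\eta\in H^1_T(X)$ we have $\eta_v-\eta_w=(\deg_C\eta)\,\alpha_{v,C}$. Moreover
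$$\int_Xf=\sum_v\frac{f_v}{e_v},\qquad P_X(q)=\sum_vq^{\lambda(v)}.$$
Here $e_v$ is a positive multiple of $\prod_{C\ni v}\alpha_{v,C}$, and $\lambda(v)$ counts the edges with $\alpha_{v,C}(\xi)<0$ for a fixed generic cocharacter $\xi$.

**(M) Morse theory.** Let $Y$ be a smooth projective $T$-variety, and let $L\in H^1_T(Y)$ lift an ample class. For a component $F$ of $Y^T$, restrict $L$ to a point of $F$ and let $\mu(F)$ be its value at $\xi$. Let $N_F^-$ be the part of the normal bundle whose weights are negative on $\xi$. Then:

- $H_T(Y)\to\bigoplus_FH_T(F)$ is injective, and $P_Y=\sum_Fq^{\operatorname{rk}N_F^-}P_F$;
- the Euler class $e(N_F^-)$ is not a zero divisor in $H_T(F)=H(F)\otimes S$;
- if $g\in H_T(Y)$ vanishes on every $F'$ with $\mu(F')>\mu(F)$, then $e(N^-_F)$ divides $g|_F$.

If $Y$ has only $(p,p)$ cohomology, then so does each $F$.

Let $\mathcal A$ be $H_T(X)$, $H_T(Y_v)$ or $\mathcal R$. Evaluation at $\xi$ gives a filtered space
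$$V(\mathcal A)=\mathcal A\otimes_S\mathbb R_\xi,\qquad Q(x,y)=\Big(\int xy\Big)(\xi),\qquad\mathfrak a=\mathcal A^1,$$
of weight $d$, $m$ or $d+m$ respectively. Here $V_k$ is the image of $\mathcal A^{\le k}$, and any homogeneous $S$-basis of $\mathcal A$ gives a basis as in Section 2. The associated graded space is $\mathcal A/S^{>0}\mathcal A$ with its intersection pairing.

**Proposition 3.1.** *Let $Y$ be a base, or a smooth connected projective $T$-variety with only $(p,p)$ cohomology. Let $L\in H_T^1(Y)$ lift an ample class. Then $Q_{sL}$ is polarized on $V(H_T(Y))$ for every $s>0$.*

*Proof.* For small $s$ this follows from (1), Lemma 2.1, and the classical Kähler package for $Y$ (see [Mc] for the simplicial toric case). So it suffices to show that $\tau(sL)\ne0$ for all $s>0$.

Let $\mathbb C^*$ act on $Y$ through $\xi$, and put $n=\dim Y$. For $N\ge n$ consider the finite Borel construction
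$$Y_N=\big(Y\times(\mathbb C^{N+1}\setminus0)\big)/\mathbb C^*\longrightarrow\mathbb P^N.$$
It is projective, and is either smooth with only $(p,p)$ cohomology or simplicial toric. Its cohomology is $H_{\mathbb C^*}(Y)/(t^{N+1})$, where $t$ is the hyperplane class. For $j\le n$, setting $t=1$ identifies $H^j(Y_N)$ with $V_j$.

There is a constant $c>0$, independent of $N$, such that $L+c't$ is ample on $Y_N$ for all $c'>c$. For a very ample linearized line bundle this follows by embedding $Y_N$ in a projective bundle $\mathbb P(\bigoplus\mathcal O(w_i))$ over $\mathbb P^N$, with the $w_i$ independent of $N$. A general $L$ is a positive combination of such classes plus a multiple of $t$.

Thus $t+sL/N$ has the Kähler package on $H(Y_N)$ for $0<s<N/c$. Apply Lemma 2.2 and formula (2), with $k=n$, to the graded space $H(Y_N)$. They show that
$$s\longmapsto\prod_{j=0}^n\Big|\det Q\big((1+sL/N)^{n+N-2j}\,\cdot\,,\cdot\big)\big|_{V_j}\Big|$$
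is log-concave on $(0,N/c)$. As $N\to\infty$ these functions converge pointwise to $\tau(sL)$. So $\tau(sL)$ is log-concave on $(0,\infty)$, and it cannot vanish between two points where it is positive. It is also the absolute value of a nonzero analytic function, so its zeros are isolated. Hence it has no zeros in $(0,\infty)$. ∎

## 4. Proof of Theorem A

Lift the given ample class to $\ell\in\mathcal R^1$. Choose $\eta\in H^1_T(X)$ lifting an ample class of $X$. Choose a cocharacter $\xi$ on which no edge weight vanishes, and on which no normal weight of a fixed component of any $Y_v$ vanishes.

Let $F$ range over the fixed components of all the $Y_v$. For $F\subseteq Y_v$, let $N_F$ be its normal bundle in $Y_v$. Let $\mu(F)$ be the value of $\ell$ as in (M), and let $\eta(F)=\eta_v(\xi)$. Put
$$\varepsilon_F=e(N_F^-)\prod_{C:\ \alpha_{v,C}(\xi)<0}\alpha_{v,C}\ \in H_T(F),\qquad\lambda(F)=\operatorname{rk}N_F^-+\lambda(v).$$
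Define a partial order by
$$F\prec F'\iff\mu(F)<\mu(F')\ \text{ and }\ \eta(F)\le\eta(F').$$

**Lemma 4.1.** *The algebra $\mathcal R$ has a homogeneous $S$-basis $\{g_{F,y}\}$, where $y$ runs over a homogeneous basis of $H(F)$, such that $g_{F,y}|_F=\varepsilon_Fy$ and $g_{F,y}|_{F'}=0$ unless $F'\preceq F$.*

*Proof.* Since $\mathcal R$ is free over $H_T(X)$, facts (G) and (M) show that $\mathcal R$ embeds in $\bigoplus_FH_T(F)$.

Suppose $g\in\mathcal R$ vanishes on all $F'\succ F$, where $F\subseteq Y_v$. We claim that $\varepsilon_F$ divides $g|_F$. Applying (M) to $Y_v$ gives $g|_F=e(N_F^-)\,g'$ for a unique $g'$.

Let $C$ be an edge from $v$ to $w$ with $\alpha_{v,C}(\xi)<0$. Then $\eta_w(\xi)>\eta_v(\xi)$. So every fixed component $F'$ of $Y_C$ with $\mu(F')>\mu(F)$ satisfies $F'\succ F$. The normal bundle of $F$ in $Y_C$ is an extension of the trivial line bundle of weight $\alpha_{v,C}$ by $N_F$. Since $\ell$ is ample on $Y_C$, fact (M) for $Y_C$ shows that $\alpha_{v,C}$ divides $g'$. These weights are pairwise coprime and $H_T(F)$ is free over $S$, so their product divides $g'$. This proves the claim.

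Take any increasing linear extension $F_1,F_2,\dots$ of $\prec$. Let $\mathcal R_i$ consist of the classes vanishing on all $F_j$ with $j>i$. By the claim, restriction gives injections
$$\mathcal R_i/\mathcal R_{i-1}\hookrightarrow\varepsilon_{F_i}H_T(F_i).\tag{5}$$
All the $Y_v$ have the same Poincaré polynomial $P_Y$, which records the degrees of a homogeneous $H_T(X)$-basis of $\mathcal R$. By (G) and (M),
$$\sum_Fq^{\lambda(F)}P_F(q)=P_X(q)P_Y(q).$$
So the sums over $i$ of the two sides of (5) have the same Hilbert series. Hence every map (5) is bijective.

To construct $g_{F,y}$, use a linear extension that begins with $\{F':F'\preceq F\}$. The resulting classes form a basis, because for any one linear extension they give bases of all the quotients in (5). ∎

On $V=V(\mathcal R)$ write $Q_{a,b}=Q_{a\eta+b\ell}$. Let $\Omega\subseteq\mathbb R^2$ be the set of $(a,b)$ for which $Q_{a,b}$ is polarized. From now on, elements of $S$ are evaluated at $\xi$, and $|y|$ denotes the degree of $y$.

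**Step 1. There is $b_0>0$ such that $(a,b_0)\in\Omega$ for all $a\ge0$.**

Let $\ell_F\in H^1(F)$ be the ample class induced by $\ell$. Localization on $X$ and on the $Y_v$ gives
$$Q_{a,b}(g,g')=\sum_v\sum_{F\subseteq Y_v}e^{a\eta(F)+b\mu(F)}\int_F\frac{g\,g'\,e^{b\ell_F}}{e_v\,e(N_F)}.$$
Multiply the basis vector $g_{F,y}$ by
$$e^{-(a\eta(F)+b\mu(F))/2}\;b^{\,|y|-(\dim F)/2}.$$
Consider the Gram matrix entry indexed by $(F,y)$ and $(F',y')$. A component $F''$ contributes only if $F''\preceq F$ and $F''\preceq F'$.

Unless $F''=F=F'$, the exponential factor in this contribution is at most $e^{-\kappa b}$ for all $a\ge0$, where $\kappa>0$ is fixed. The remaining factor is independent of $a$ and grows at most polynomially in $b$. So these contributions tend to zero as $b\to\infty$, uniformly in $a\ge0$.

The contribution with $F''=F=F'$ is
$$b^{\,|y|+|y'|-\dim F}\int_Fy\,y'\,e^{b\ell_F}\,u_F,\qquad u_F=\frac{\varepsilon_F^2}{e_v\,e(N_F)}\in H(F).$$
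The degree $j$ part of $u_F$ contributes a constant times $b^{-j}$. So the limit is $u_F^0\int_Fyy'e^{\ell_F}$, where the constant term $u_F^0$ has sign $(-1)^{\lambda(F)}$.

The vector $g_{F,y}$ has degree $\lambda(F)+|y|$. By Lemma 2.1 and the Kähler package for each $F$, the limiting block diagonal matrix is polarized. Step 1 follows by openness.

**Step 2. A rescaling that extends to $b=0$.**

Let $\{y_i\}$ be a homogeneous $H_T(X)$-basis of $\mathcal R$. For a vertex $v$ put
$$G^v(b)_{ij}=b^{\,|y_i|+|y_j|-m}\int_{Y_v}y_iy_je^{b\ell}.$$
This is the matrix (1) for $Y_v$, so it is entire in $b$. It is polarized for $b>0$ by Proposition 3.1, and for $b=0$ by Lemma 2.1.

Put $p=m-|y_i|-|y_j|$. The entry $G^v(0)_{ij}$ is zero if $p<0$. Otherwise it equals $\pi_*(y_iy_j\ell^p)/p!$, which lies in $H^0_T(X)=\mathbb R$. Thus $G^v(0)=G(0)$ does not depend on $v$.

Apply Lemma 4.1 to the trivial fibration $\mathcal R=H_T(X)$ and the class $\eta$. It gives an $S$-basis $\{f^v\}$ of $H_T(X)$ in which $f^v$ has degree $\lambda(v)$, $f^v_v\neq0$, and $f^v_u=0$ unless $u=v$ or $\eta_u<\eta_v$. For $b>0$, the Gram matrix of $Q_{a,b}$ in the basis $b^{\,|y_i|-m/2}f^vy_i$ is
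$$K(a,b)_{(v,i),(w,j)}=\sum_u\frac{f^v_u\,f^w_u\,e^{a\eta_u}}{e_u}\,G^u(b)_{ij}.$$
This matrix is continuous up to $b=0$. It has two further properties.

(i) *$K(a,0)$ is polarized for every $a>0$.* It is the tensor product of $G(0)$ with the Gram matrix of $Q_{a\eta}$ for $X$, so Proposition 3.1 applies.

(ii) *There is $a_0>0$ such that $K(a_0,b)$ is polarized for all $b\in[0,b_0]$.* Rescale the index $(v,i)$ by $e^{-a\eta_v/2}$. As $a\to\infty$, the matrix converges, uniformly for $b\in[0,b_0]$, to
$$\bigoplus_v\frac{(f^v_v)^2}{e_v}\,G^v(b).$$
Since $e_v$ has sign $(-1)^{\lambda(v)}$, these limits form a compact family of polarized matrices.

**Step 3. Conclusion.**

Let $0<\epsilon<a_0$. By (i) and compactness, there is $\delta$ with $0<\delta<\min(\epsilon,b_0)$ such that $[\epsilon,a_0]\times\{\delta\}\subset\Omega$. By Step 1 and (ii), the polygonal path
$$(0,b_0)\to(a_0,b_0)\to(a_0,\delta)\to(\epsilon,\delta)$$
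lies in $\Omega$. Hence the origin is in the closure of the component of $\Omega$ containing $(0,b_0)$.

That component is open, and it is convex by Lemma 2.2. So it contains $(0,b)$ for all $0<b\le b_0$. By Lemma 2.3, $\ell$ has the Kähler package on $\operatorname{gr}V=R$. ∎

## 5. Vector bundles

**Proof of Theorem B.** Symmetric polynomials in the multisets $(E_i)_v$ satisfy the congruences in (G), so the equivariant Chern classes exist. Define $\mathcal R$ by the presentation in the theorem, with $H_T(X)$ in place of $H(X)$. Let $\pi_*$ take the coefficient of $\prod\zeta_i^{r_i-1}$ in the monomial basis.

On an edge $C$, a matched pair $(u,u')$ is the pair of weights of an equivariant line bundle of degree $(u-u')/\alpha_{v,C}$. So $E_i$ defines an actual split equivariant bundle on $C$. Let $Y_C$ be the fiber product of the associated projective bundles of rank one quotients. The projective bundle formula shows that this is a skeletal fibration, with $\zeta_i$ restricting to $\mathcal O_i(1)$.

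Let $\phi$ be the class of a fiber of $Y_C\to C$. The classes $\phi$ and $\zeta_i-d(E_i,C)\phi$ are globally generated, and together they embed $Y_C$ in a product of projective spaces. By hypothesis, $\eta+\sum a_i\zeta_i$ restricts to a combination of all of them with positive coefficients. It is therefore ample, and Theorem A applies. ∎

**Example 5.1 (Matroids and polymatroids).** Attach a character $u_i$ to each element of a matroid. Take a projective simplicial fan such that $\max_B\sum_{i\in B}u_i$, taken over bases $B$, is linear on each cone. Let $E_v$ be the multiset of characters of a basis that attains the maximum on the cone $v$.

On crossing a wall, the greedy basis changes by a sequence of exchanges $i\to j$ with $u_i-u_j\in\mathbb Z_{\ge0}\alpha_{v,C}$. So $E$ is nef. These are the bundles of [LP]. Polymatroids give such bundles through the multisymmetric lift of [CHLSW].

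For the applications we use the **descent lemma** ([CKS, Lemma 1.16]; see [Ca, Theorem 3.2]). Suppose every class in a nonempty open convex cone $\mathcal K\subseteq A^1$ has the Kähler package, and let $x\in\overline{\mathcal K}$. Then every class in $\mathcal K$ has the Kähler package on $A/\operatorname{ann}(x)$, with degree map $y\mapsto\deg(xy)$.

It has the following standard consequence.

**(L)** *For $\ell_1,\dots,\ell_p\in\overline{\mathcal K}$, the polynomial $\deg\big((\sum x_i\ell_i)^n\big)$ is Lorentzian or zero.*

Indeed, for classes in $\mathcal K$, repeated descent shows that all coefficients are positive and that every quadratic partial derivative has at most one positive eigenvalue. Such a polynomial is Lorentzian [BH]. Now pass to the limit.

The next argument uses the Vandermonde class in the manner of [LS].

**Proposition 5.2.** *Let $R$ come from a skeletal fibration over $X$, and let $E$ be a nef combinatorial vector bundle of rank $r$ on $X$. Then every ample $\ell\in R^1$ has the Kähler package on $R/\operatorname{ann}c_r(E)$, with degree map $y\mapsto\deg(c_r(E)y)$.*

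*Proof.* Take the fiber product of the fibration with $r$ copies of the projectivization of $E$. Its ring $R'$ is obtained from $R$ by adjoining $\zeta_1,\dots,\zeta_r$. For small $\epsilon>0$ the class
$$\ell'=\ell-\epsilon c_1(E)+\epsilon\sum_i\zeta_i$$
is ample, and each $\zeta_i$ lies in the closure of the ample cone. By Theorem A and descent, $\ell'$ has the Kähler package on $R''=R'/\operatorname{ann}(\zeta_1\cdots\zeta_r)$.

The symmetric group permuting the $\zeta_i$ fixes $\ell'$ and the degree map. So hard Lefschetz and the Hodge–Riemann relations restrict to the sign-isotypic part of $R''$.

The sign-isotypic part of $R'$ is the top exterior power of a free $R$-module of rank $r$. It is freely generated by $\Delta=\prod_{i<j}(\zeta_i-\zeta_j)$. On it, $\sum\zeta_i$ acts by the trace $c_1(E)$, and $\prod\zeta_i$ acts by the determinant $c_r(E)$. Hence the sign-isotypic part of $R''$ is $(R/\operatorname{ann}c_r(E))\,\Delta$, and $\ell'$ acts on it as $\ell$.

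Finally, $\deg_{R'}(y\Delta^2)=(-1)^{\binom r2}r!\,\deg_R(y)$ for $y\in R$. This sign cancels the one caused by the degree shift $\binom r2$. ∎

**Remark.** The Bergman class of a loopless matroid is the top Chern class of its tautological quotient class [BEST], which is a bundle as in Example 5.1. Given Poincaré duality for matroid Chow rings, Proposition 5.2 with $R=H(X)$ therefore recovers the Kähler package of [AHK] for strictly submodular functions, on which [CHLSW] rests.

**Proof of Theorem C.**

(1) A toric vector bundle splits equivariantly on each invariant curve [HMP]. So $\mathcal E$ defines a combinatorial vector bundle $E$ on the complex toric variety with the same fan. The real Chow ring of $\mathbb P(\mathcal E)$ is the ring $R$ of Theorem B. It satisfies Poincaré duality, so rational, homological and numerical equivalence agree.

Write an ample class as $\eta+a\zeta$ with $a>0$. It has positive degree on the section over an edge $C$ given by a summand of least degree. Thus $\deg_C\eta+a\,d(E,C)>0$, and Theorem B applies.

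(2) Let $X'=X\times\prod_j\mathbb P^{\operatorname{rk}F_j}$, which is a base for the product torus. Let $\vartheta_j$ be the hyperplane classes. The combinatorial bundle $F=\bigoplus_jF_j\otimes\mathcal O(\vartheta_j)$ is nef, and
$$c_{\rm top}(F)=\prod_j\sum_kc_k(F_j)\,\vartheta_j^{\operatorname{rk}F_j-k}.$$
Let $R$ be the ring of Theorem B for the pullbacks of the $E_i$ to $X'$. Then
$$\deg\Big(c_{\rm top}(F)\prod_i\zeta_i^{a_i+r_i-1}\prod_j\vartheta_j^{b_j}\Big)=\int_X\prod_is_{a_i}(E_i)\prod_jc_{b_j}(F_j).$$
By Proposition 5.2 and (L), the volume polynomial of the $\zeta_i$ and $\vartheta_j$ on $R/\operatorname{ann}c_{\rm top}(F)$ is Lorentzian or zero. Differentiate it $r_i-1$ times in each $x_i$. This preserves the property, and gives a positive multiple of the normalization of the polynomial in the statement.

(3) Larson and Stapledon [LS, §1] prove that $\int s_\lambda\ge0$ whenever the projective bundle ring has the Kähler package for all $\eta+a\zeta$ with $\eta$ ample and $a>0$. They prove strict positivity, for $\lambda$ with at most $\operatorname{rk}E$ parts, if in addition $\zeta$ satisfies hard Lefschetz. Theorem B supplies these hypotheses. ∎

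## 6. Symplectic matroids and delta-matroids

For a toric base we identify $H_T(X)$ with the continuous piecewise polynomial functions on the fan. The weight $\alpha_{v,C}$ is then the primitive linear form that vanishes on the wall $C$ and is positive on the cone $v$.

Let $t_1,\dots,t_n$ be coordinates on $\mathbb R^n$, and put $t_{\bar i}=-t_i$ and $t^+=\max(t,0)$. Let $X$ be the smooth toric variety of the chambers of the hyperplanes $t_a=t_b$, for distinct $a,b\in[n]\sqcup[\bar n]$.

A subset of $[n]\sqcup[\bar n]$ is **admissible** if it contains no pair $\{i,\bar i\}$. A **symplectic matroid** $M$ of rank $r\geq 1$ is a nonempty family of admissible $r$-sets, called bases, with the following property [BGW]. For each chamber $v$ there is a basis $B_v$ that maximizes $|B\cap\{a:t_a>c\}|$ simultaneously for all $c\in\mathbb R$ and all $t\in v$. The case $r=n$ is that of delta-matroids.

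A set is **independent** if it is contained in a basis. For admissible $A$ put $\rho(A)=\max_B|A\cap B|$, and define
$$U_M(u,v)=\sum_{A\text{ admissible}}u^{\,n-|A|}\,v^{\,|A|-\rho(A)}.$$
For delta-matroids this is the $U$-polynomial of [EFLS]; see [La, Proposition 3.1].

**Lemma 6.1.** *The multisets $\mathcal I_v=\{t_a:a\in B_v\}$ and $\mathcal Q_v=\{t_a^+|_v:a\in B_v\}$ define nef combinatorial vector bundles on $X$.*

*Proof.* Let $v,w$ be adjacent chambers, with reflection $s$ and weight $\alpha$ at $v$. The basis $B_v$ maximizes $\sum_{a\in B}t_a$ on $v$. So the forms $\sum_{B_v}t_a$ and $\sum_{B_w}t_a$ agree on the wall, and the first minus the second is a nonnegative multiple of $\alpha$. They have the same Euclidean norm, so $B_w$ is $B_v$ or $sB_v$.

Match each element of $B_v\cap B_w$ with itself, and each $a\in B_v\setminus B_w$ with $sa$. By admissibility, $B_v\setminus B_w$ either has at most one element, or has the form $\{a,\bar b\}$ with $sa=b$. In both cases the differences $t_a-t_{sa}$ for $a\in B_v\setminus B_w$ are all equal. Hence they are nonnegative multiples of $\alpha$, and $\mathcal I$ is nef.

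Equivalently, each matched pair defines a convex function on $v\cup w$. The positive part of this function is again convex, and is linear on each of the two chambers. So $\mathcal Q$ is nef. ∎

The functions $h_i=t_i^+$ and $\gamma=\max_i|t_i|$ define nef line bundles. The class $h_i$ is pulled back from a point of $\mathbb P^1$. So in $H(X)$ we have $h_i^2=0$ and $|t_i|=2h_i$. Define the equivariant class
$$g=c(\mathcal Q,w)\,s(\mathcal Q,z)\prod_i(1-z|t_i|).$$
For delta-matroids, the next identity is a reformulation of the intersection computations in [EFLS]. We give a proof that covers all ranks.

**Proposition 6.2.** *In ordinary cohomology,*
$$\int_X\frac{g\,\prod_i(1+xh_i)}{1-y\gamma}=\sum_{A\text{ admissible}}x^{\,n-|A|}(y+w)^{\rho(A)}(y-z)^{|A|-\rho(A)}.\tag{6}$$

*Proof.* Let $K\subseteq[n]$ have size $k$. The class $\prod_{i\notin K}h_i$ is that of a general fiber of $X\to(\mathbb P^1)^{[n]\setminus K}$. Integrating against it amounts to restricting piecewise polynomials to $\mathbb R^K$ with its chamber fan. The set $K=\emptyset$ contributes $x^n$, so assume $k\ge1$.

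The orthants of $\mathbb R^K$ are the sets $\{t_a>0\text{ for }a\in A\}$, where $A$ is admissible with support $K$. At a point of this orthant in the closure of a chamber $v$,
$$g=\prod_{a\in A\cap B_v}(1+wt_a)\prod_{a\in A\setminus B_v}(1-zt_a).$$
Since $A$ is an upper segment of the order defined by $v$, we have $|A\cap B_v|=\rho(A)$.

By localization, the integral of $g/(1-y\gamma)$ over the fiber is the constant term of $\sum_A\Phi_A/\prod_{a\in A}t_a$, where
$$\Phi_A(t;y,z,w)=\Big(\prod_{a\in A}t_a\Big)\sum_{(a_1,\dots,a_k)}\frac{g|_{t_{a_1}>\dots>t_{a_k}>0}}{(1-yt_{a_1})(t_{a_1}-t_{a_2})\cdots(t_{a_{k-1}}-t_{a_k})\,t_{a_k}}.$$
The sum is over the orderings of $A$. The poles along $t_a=t_b$ cancel by continuity, so $\Phi_A$ is a power series. The contribution of $A$ is the coefficient of $\prod_{a\in A}t_a$ in $\Phi_A$.

First let $y=0$. On the whole orthant, the degree $k$ part of $g$ is $w^{\rho(A)}(-z)^{k-\rho(A)}\prod t_a$. Also
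$$\sum_{(a_1,\dots,a_k)}\frac1{(t_{a_1}-t_{a_2})\cdots(t_{a_{k-1}}-t_{a_k})\,t_{a_k}}=\frac1{\prod_{a\in A} t_a}.$$
So the required coefficient is $w^{\rho(A)}(-z)^{k-\rho(A)}$.

For general $y$, substitute $t_a=t'_a/(1+yt'_a)$. In each summand, the denominator becomes the $y=0$ denominator in the variables $t'$, divided by $\prod(1+yt_a')^2$. It follows that
$$\Phi_A(t;y,z,w)=\Phi_A(t';0,z-y,w+y).$$
Since $t'_a\equiv t_a$ modulo $t_a^2$, the change of variables does not affect squarefree coefficients. The coefficient is therefore $(y+w)^{\rho(A)}(y-z)^{k-\rho(A)}$. ∎

**Proof of Theorem D.** The right side of (6) equals
$$(y+w)^n\,U_M\Big(\frac x{y+w},\frac{y-z}{y+w}\Big).$$
Replace $x$ by $x+2z$ in (6). Since $(1-2zh_i)(1+(x+2z)h_i)=1+xh_i$, we get
$$\int_X\frac{c(\mathcal Q,w)\,s(\mathcal Q,z)\prod_i(1+xh_i)}{1-y\gamma}=(y+w)^n\,U_M\Big(\frac{2z+x}{y+w},\frac{y-z}{y+w}\Big).$$
Here $\prod(1+xh_i)$ is the Chern polynomial of the nef bundle $\bigoplus\mathcal O(h_i)$, and $(1-y\gamma)^{-1}$ is the Segre polynomial of $\mathcal O(\gamma)$. So Theorem C(2) applies.

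If $r=n$ and $z=w=q$, then $g=c(\mathcal I,q)$, because $a\notin B_v$ is equivalent to $\bar a\in B_v$. Theorem C(2) then applies directly to (6), and gives the assertion for delta-matroids.

Finally, put $y=z=0$ in (6). This gives $\int_Xc_k(\mathcal Q)\,e_{n-k}(h_1,\dots,h_n)=I_k$, where $e_j$ is the elementary symmetric polynomial. The nef class $h=\sum h_i$ satisfies $h^j=j!\,e_j(h_1,\dots,h_n)$. Hence
$$\int_X\frac{c(\mathcal Q,w)}{1-xh}=\sum_k(n-k)!\,I_k\,w^kx^{n-k}.$$
By Theorem C(2), the sequence $(n-k)!\,I_k$ is log-concave. This is the stated inequality. ∎

## 7. Coxeter matroids

Let $T\subset G$ be a maximal torus, and let $L$ be an ample $G$-equivariant line bundle on $G/P$. Its weights $L_x$ at the fixed points $x$ form one $W$-orbit. A **Coxeter matroid** is a nonempty set $M$ of fixed points such that every edge of $\operatorname{conv}\{L_x:x\in M\}$ is parallel to a root [BGW]. For each Weyl chamber $v$ there is then a unique $x(v)\in M$ for which $L_{x(v)}$ is maximal on $v$.

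Let $C$ be an edge of $X_W$ with vertices $v,w$. Its weight $\alpha=\alpha_{v,C}$ is a root, and $L_{x(v)}-L_{x(w)}$ is a nonnegative multiple of $\alpha$. The two weights have equal norm, so $x(w)$ is $x(v)$ or $s_\alpha x(v)$. In the second case, an invariant curve of $G/P$ joins the two points. Its weight at $x(v)$ is $\pm\alpha$, and the sign is $+$ because $L$ has positive degree on it.

In either case there is an equivariant morphism $C\to G/P$ sending $v$ to $x(v)$ and $w$ to $x(w)$. By (G), the rule $(f_M^*\beta)_v=\beta_{x(v)}$ therefore defines an $S$-algebra map $H_T(G/P)\to H_T(X_W)$. It induces the map $f_M^*$ of Theorem E.

**Proof of Theorem E.** We may assume $k\ge1$. Let $X\subseteq X_W$ be a $k$-dimensional orbit closure. It is a base.

Let $\mathrm{Fl}$ be the full flag variety of $G$, of dimension $N$, and let $P_i$ be the minimal parabolic subgroups. For a word $i_1,\dots,i_l$ put
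$$Z=\{(b_0,\dots,b_l)\in\mathrm{Fl}^{\,l+1}:b_{j-1}\text{ and }b_j\text{ have the same image in }G/P_{i_j}\}.$$
Let $p\colon Z\to G/P$ take the image of $b_0$, and let $\psi\colon Z\to\mathrm{Fl}$ take $b_l$. Both maps are smooth, projective and $G$-equivariant.

A fiber of $\psi$ is a Bott–Samelson variety. Choose the word so that $p$ maps this fiber birationally onto a Schubert variety of class $\sigma$. For an ample class $\omega$ on $\mathrm{Fl}$ we then have
$$p_*\big((\psi^*\omega)^N\big)=c\,\sigma\quad\text{with }c>0.$$

The map $p$ is a tower of $\mathbb P^1$-bundles over the flag bundle $\mathrm{Fl}\to G/P$. So its fibers have only $(p,p)$ cohomology, and $H_T(Z)$ is free over $H_T(G/P)$ by the Leray–Hirsch theorem. Consequently
$$\mathcal R=H_T(X)\otimes_{H_T(G/P)}H_T(Z),\qquad\pi_*=1\otimes p_*,\qquad Y_C=C\times_{G/P}Z$$
define a skeletal fibration over $X$.

The sum of an ample class on $X$ and an ample class on $Z$ is ample on every $Y_C$. So $\psi^*\omega$ lies in the closure of the ample cone of $R$. Theorem A, in degree zero, now gives
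$$0\le\deg\big((\psi^*\omega)^N\big)=c\int_Xf_M^*\sigma.\qquad∎$$

## References

[AHK] K. Adiprasito, J. Huh, E. Katz, *Hodge theory for combinatorial geometries*, Ann. of Math. 188 (2018).

[ADH] F. Ardila, G. Denham, J. Huh, *Lagrangian geometry of matroids*, J. Amer. Math. Soc. 36 (2023).

[AB] M. Atiyah, R. Bott, *The moment map and equivariant cohomology*, Topology 23 (1984).

[BEST] A. Berget, C. Eur, H. Spink, D. Tseng, *Tautological classes of matroids*, Invent. Math. 233 (2023).

[BGW] A. Borovik, I. Gelfand, N. White, *Coxeter Matroids*, Birkhäuser, 2003.

[BH] P. Brändén, J. Huh, *Lorentzian polynomials*, Ann. of Math. 192 (2020).

[Br] M. Brion, *The structure of the polytope algebra*, Tohoku Math. J. 49 (1997).

[Ca] E. Cattani, *Mixed Lefschetz theorems and Hodge–Riemann bilinear relations*, IMRN (2008); arXiv:0707.1352.

[CKS] E. Cattani, A. Kaplan, W. Schmid, *$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure*, Invent. Math. 87 (1987).

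[CHLSW] C. Crowley, J. Huh, M. Larson, C. Simpson, B. Wang, *The Bergman fan of a polymatroid*, arXiv preprint, 2022.

[EFLS] C. Eur, A. Fink, M. Larson, H. Spink, *Signed permutohedra, delta-matroids, and beyond*, Proc. Lond. Math. Soc. 128 (2024); arXiv:2209.06752.

[GKM] M. Goresky, R. Kottwitz, R. MacPherson, *Equivariant cohomology, Koszul duality, and the localization theorem*, Invent. Math. 131 (1998).

[GZ] V. Guillemin, C. Zara, *1-skeleta, Betti numbers, and equivariant cohomology*, Duke Math. J. 107 (2001).

[HMP] M. Hering, M. Mustață, S. Payne, *Positivity properties of toric vector bundles*, Ann. Inst. Fourier 60 (2010).

[KK] M. Kashiwara, T. Kawai, *The Poincaré lemma for variations of polarized Hodge structure*, Publ. RIMS 23 (1987).

[Ki] F. Kirwan, *Cohomology of Quotients in Symplectic and Algebraic Geometry*, Princeton University Press, 1984.

[La] M. Larson, *Rank functions and invariants of delta-matroids*, arXiv:2305.01008.

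[LP] M. Larson, E. Partida, *Hodge theory for combinatorial projective bundles*, arXiv:2604.21925.

[LS] M. Larson, A. Stapledon, *Positivity properties of Schur classes*, arXiv:2609.13025.

[Li] E. Li, *Schubert positivity for filtered bundles*, arXiv:2611.31862.

[Mc] P. McMullen, *On simple polytopes*, Invent. Math. 113 (1993).

[Sp] H. Spink, *Combinatorial Bloch–Gieseker inequalities on toric surfaces*, arXiv:2611.24692.
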